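\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}\newcommand{\ga}{\gamma}\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}\newcommand{\si}{\sigma}
\newcommand{\mm}{\mathfrak m}\newcommand{\fs}{\mathfrak s}\newcommand{\ee}{\mathbf e}
\newcommand{\LL}{\mathscr L}\newcommand{\VV}{\mathscr V}\newcommand{\RR}{\mathcal R}
\newcommand{\sV}{\mathsf V}\newcommand{\sO}{\mathsf O}
\newcommand{\sG}{\mathsf G}\newcommand{\sS}{\mathsf S}
\newcommand{\Cc}{\mathcal C^{-3/5}}
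\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Weak universality of $\Phi^4_3$ for particle systems]
{Weak universality of $\Phi^4_3$ for particle systems\\ with Kac interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a finite-range particle system on $\Z^3$ that is exponentially ergodic and symmetric under a spin flip and a point reflection. We let its rates depend on the average of a local observable over a ball of radius $\ga^{-1}$. Reversibility is not assumed, and the invariant measure need not be known. We prove that near a supercritical pitchfork bifurcation of the mean field equation, the rescaled average converges in law to the dynamic $\Phi^4_3$ model. The coefficients of the limit are response coefficients of the short-range system. Among the systems covered are the Ising model with a Kac interaction added to any subcritical nearest-neighbour interaction, and non-reversible majority rules.

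No discrete regularity structure is constructed. We compare the particle system with the limiting equation by perturbation theory of finite order on short time intervals, and join the intervals by a Lindeberg replacement.
\end{abstract}
\maketitle

\section{Introduction}

This article derives the equation
\begin{equation}\label{e:SPDE}
\partial_tX=D\Delta X-g\,(X^3-\infty X)+AX+\fs\,\xi,\qquad x\in\T^3,
\end{equation}
where $\xi$ is space-time white noise, from a general class of interacting particle systems.

The \emph{weak universality} conjecture says that \eqref{e:SPDE} governs any system with a non-conserved, sign-symmetric order parameter that is close to a mean field critical point. The microscopic rules should affect only the constants. In particular, detailed balance should be irrelevant, as Grinstein, Jayaprakash and He argued for the Ising universality class \cite{GJH}.

For particle systems, the conjecture has mostly been studied in the Ising--Kac model, where it was formulated in \cite{GLP}. The one-dimensional case is treated in \cite{BPRS,FR}. Mourrat and Weber \cite{MW} settled dimension two, where a renormalisation first appears, and their method was extended to other spin spaces in \cite{SW,Ib}. Dimension three was settled by Grazieschi, Matetski and Weber \cite{GMW} by means of a discrete version of Hairer's regularity structures \cite{H}. This is the result closest to ours. In these models a spin feels the others only through the Kac average. The drift of the average is then an explicit function of the average, and the proofs start from this closed equation. General results in dimension three are available when the microscopic model is itself a stochastic PDE with additive noise \cite{HX,SX,FG,EX}.

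The closed equation is lost as soon as neighbouring spins interact, as they do in the setting of Lebowitz and Penrose \cite{LP}. The average of one local function then drives the averages of infinitely many others. The response to the Kac field has memory, and the noise depends on the solution. Without detailed balance there is also no formula for the local equilibria. In dimension three these effects cannot be discarded as small errors: they move the critical parameter by an amount of order $\ga^3$, while the critical window has width $\ga^6$.

Theorem~\ref{t:main} establishes the convergence to \eqref{e:SPDE} in this generality. Apart from two symmetries and the non-degeneracy of the bifurcation, its only hypothesis is that the short-range system is exponentially ergodic.

The proof has three steps. Let $\eps=\ga^3$ be the range of the Kac interaction in macroscopic units.
\begin{enumerate}
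\item Polynomials in the Kac averages of all quasi-local functions form an algebra on which the generator has an expansion in powers of $\sqrt\eps$. This gives a formal series for the moments of the field.
\item We bound each term of the series and show that it is close to the corresponding term for a regularisation of \eqref{e:SPDE}. On a time interval of length $\eps^\delta$ each order gains a power of $\eps$. Finitely many terms therefore give the true moments to any polynomial accuracy.
\item We replace the particle system by the equation one interval at a time.
\end{enumerate}
The solution theory of \eqref{e:SPDE} enters only in the last step, and only for Gaussian noise.

Several ingredients are classical. The graphs are those of Martin, Siggia and Rose \cite{MSR}. They are estimated by Polchinski's induction over scales \cite{Pol}, with scales defined by cutting the heat kernel in time. Kupiainen \cite{Kup} and Duch \cite{Du} have used such flows for singular SPDEs, acting on random effective equations. Here the flow acts on deterministic coefficients of expectations, which is why a solution-dependent jump noise causes no difficulty. The last step is Lindeberg's method, in the form used for weak errors of numerical schemes \cite{TT}.

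\subsection{Structure of the article}
The model and the theorem are in Section~\ref{s:setting}, and Section~\ref{s:limit} lists what we use about \eqref{e:SPDE}. Section~\ref{s:linear} expands the generator and studies its linear part. The series is set up in Section~\ref{s:graphs} and estimated in Section~\ref{s:renorm}. Section~\ref{s:window} turns these estimates into statements about the process, and Section~\ref{s:proof} concludes. An appendix contains a bound on the short-range semigroup.

\subsection{Notation}
We write $a\lesssim b$ if $a\le C(\log\ga^{-1})^Cb$ with $C$ independent of $\ga$. For a random variable $W$, we write $W\prec w$ if $\|W\|_{L^p}\le C(p,\kappa)\eps^{-\kappa}w$ for all $p<\infty$ and $\kappa>0$. A quantity is \emph{negligible} if it is $O(\eps^p)$ for every $p$. The space $\Cc$ is the closure of the smooth functions in $B^{-3/5}_{\infty,\infty}(\T^3)$, where $\T^3=(\R/\Z)^3$. Distances in space-time are parabolic.

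\section{Setting and main result}\label{s:setting}

\subsection{The short-range system}
Configurations $\si$ are maps from $\Z^3$ to a finite set $\mathcal S$, and $\tau_y\si=\si(\cdot+y)$. We are given finitely many \emph{moves} $\si\mapsto\si^\iota$, which read and modify $\si$ only in a fixed box around the origin. Their rates $c_\iota(\si,h)\ge0$ depend on $\si$ in that box, and smoothly on a field $h\in\R$. With $\si^{z,\iota}=\tau_{-z}((\tau_z\si)^\iota)$, set
\[
\LL_z^hf(\si)=\sum_\iota c_\iota(\tau_z\si,h)\big(f(\si^{z,\iota})-f(\si)\big),\qquad
L=\sum_z\LL_z^0,\qquad P_t=e^{tL}.
\]
We also fix a local function $\mm$. Let $\osc_wf$ be the oscillation of $f$ in the variable $\si(w)$.

\smallskip\noindent\textbf{(H1)} There are a probability measure $\nu$ and $c,C>0$ such that
\[
\|P_tf-\nu(f)\|_\infty\le Ce^{-ct}\textstyle\sum_w\osc_wf\qquad\text{for all local }f.
\]

\noindent\textbf{(H2)} Some involution of $\mathcal S$, applied at all sites, turns $\LL^h_z$ into $\LL_z^{-h}$ and $\mm$ into $-\mm$. The reflection $z\mapsto-z$ turns $\LL_z^h$ into $\LL^h_{-z}$ and preserves $\mm$.

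\smallskip
The words \emph{odd} and \emph{even}, applied to functions of $\si$, refer to the involution. Let $c_\iota^{(a)}$ be the coefficient of $h^a$ in the Taylor series of $c_\iota$. Put $\nabla_\iota f(\si)=f(\si^\iota)-f(\si)$ and
\[
D_\iota f=\sum_w\nabla_\iota(f\circ\tau_w),\qquad B_af=\sum_\iota c_\iota^{(a)}D_\iota f,\qquad
(-L)^{-1}f=\int_0^\infty(P_tf-\nu(f))\,dt .
\]
Define linear functionals by $\pi_0=\nu$ and $\pi_n=\sum_{a=1}^n\pi_{n-a}B_a(-L)^{-1}$, and let
\[
M_n=\pi_n(\mm),\qquad r(t)=\nu(B_1P_t\mm),\qquad \hat r(\la)=\int_0^\infty e^{-\la t}r(t)\,dt .
\]
These are well defined by Appendix~\ref{s:app}. Any translation invariant stationary measure in a constant field $h$ gives $\mm$ the mean $M_1h+M_3h^3+O(h^4)$, as one sees by iterating the stationarity equation. The function $r$ is the linear response to a pulse of field, and $\hat r(0)=M_1$.

Let $K\ge0$ be smooth, radial and compactly supported, with $\int K=1$ and $\int|x|^2K=6$. The last hypothesis describes a non-degenerate supercritical pitchfork.

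\smallskip\noindent\textbf{(H3)} We have $M_1=1$, $M_3<0$ and $\int t\,r(t)\,dt>0$. The equation $\hat K(q)\hat r(\la)=1$ has no solution with $q\in\R^3$ and $\operatorname{Re}\la\ge0$ other than $(q,\la)=(0,0)$. The constant $\fs$ below is not zero.

\smallskip
The coefficients in \eqref{e:SPDE} are
\begin{equation}\label{e:coef}
D=\Big(\int_0^\infty t\,r(t)\,dt\Big)^{-1},\qquad g=-DM_3,\qquad
\fs^2=\sum_\iota\nu\big(c^{(0)}_\iota(D_\iota e)^2\big),\quad\text{where }e=D(-L)^{-1}\mm .
\end{equation}

\subsection{The Kac coupling}
Let $\ga^{-1}$ be an integer, $\eps=\ga^3$ and $\eta=\sqrt\eps$. On the torus $(\Z/\ga^{-4}\Z)^3$ we consider the generator
\[
\LL=\sum_z\LL_z^{h(z)},\qquad h(z)=\beta\ga^3\sum_yK(\ga(y-z))\,\mm(\tau_y\si).
\]
The formula for $h$ makes sense for real $z$. The rescaled field is
\[
X_\ga(t,x)=\ga^{-3}\,h(\ga^{-6}t,\ga^{-4}x),\qquad t\ge0,\ x\in\T^3 .
\]
We start in local equilibrium with a profile $X^0\in C^\infty(\T^3)$, prepared as follows. The configuration at time $-t_\ga=-(\log\ga)^2$ is arbitrary. During $[-t_\ga,0]$ the system runs in the frozen field $h(z)=\eps X^0(\ga^4z)$. From time $0$ on it runs with generator $\LL$.

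\subsection{Main result}
\begin{theorem}\label{t:main}
Assume \textup{(H1)--(H3)}. There are numbers $\beta_\ga=1+O(\ga^3)$ with the following property. Let $A\in\R$, $X^0\in C^\infty(\T^3)$ and $\beta=\beta_\ga+\ga^6A/D$. Then, as $\ga\to0$, the field $X_\ga$ converges in law in $\mathcal D(\R_+,\Cc)$ to the solution of \eqref{e:SPDE} with coefficients \eqref{e:coef} and initial datum $X^0$.
\end{theorem}

\begin{remark}[Attractive systems]
Suppose that $\mathcal S=\{\pm1\}$ and that the moves are spin flips with positive attractive rates. Suppose also that $h$ favours $+1$ at first order and that $\mm$ is a positive multiple of $\si(0)$. Then $r\ge0$ and $r(0)>0$, and we can normalise $\mm$ so that $M_1=1$. It follows that $|\hat r(\la)|<1$ for $\la\ne0$ with $\operatorname{Re}\la\ge0$. Also $\fs\neq0$, since $\nu(B_1e)=D$. So (H3) reduces to $M_3<0$. This can always be arranged by replacing $h$ with $h-Ch^3$ in the rates. Hypothesis (H1) holds for every rule with enough noise \cite[Theorem I.4.1]{Lig}, for instance for noisy majority rules, which are in general not reversible.
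\end{remark}

\begin{remark}[Ising models]
Take the flip rate $\frac12\big(1-\si(0)\tanh(J\sum_{y\sim0}\si(y)+h)\big)$ with $0\le J<J_c$. If $K(0)=0$, the coupled system is the Glauber dynamics for the sum of a nearest-neighbour and a Kac Hamiltonian. Hypothesis (H1) follows from weak mixing, which holds for all $J<J_c$; see \cite{MO}. The Lebowitz inequality gives $M_3<0$. For $J=0$ we find $r(t)=e^{-t}$, $D=1$, $g=\frac13$ and $\fs^2=2$, which are the constants of \cite{MW,GMW}.
\end{remark}

\begin{remark}
The proof determines $\beta_\ga$ from finitely many graphs, but we do not evaluate them. The theorem concerns the limit $\ga\to0$ on bounded macroscopic time intervals. It makes no claim about critical behaviour at fixed $\ga$.
\end{remark}

\section{The limiting equation}\label{s:limit}

Let $\xi_\eps$ be $\xi$ mollified in space by a smooth radial Fourier cutoff at frequency $\eps^{-1}$. Let $\Phi^\eps_{t,t'}$ be the solution map, from time $t$ to time $t'$, of
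\begin{equation}\label{e:reg}
\partial_tX=D\Delta X-gX^3+(C_\eps+A)X+\fs\,\xi_\eps .
\end{equation}
Let $\mathfrak c_\eps$ be the variance at time $1$ of the solution of $\partial_tZ=D\Delta Z+\fs\xi_\eps$ with $Z(0)=0$.

\begin{proposition}[\cite{H,CC,MW3,MWX}]\label{p:limit}
There are constants $C_\eps=3g\mathfrak c_\eps+O(\log\eps^{-1})$, independent of $A$, such that the following hold for all $T$ and $R$.
\begin{enumerate}
\item For smooth $X^0$, the process $\Phi^\eps_{0,\cdot}(X^0)$ converges in probability in $C([0,T],\Cc)$.
\item Consider the supremum over $0\le t\le t'\le T$ of the $C^{50}$ norm of $\Phi^\eps_{t,t'}$, as a map from the ball of radius $R$ in $\Cc$ to $\Cc$. These random variables are tight as $\eps\to0$.
\end{enumerate}
\end{proposition}

The limit in (1) is by definition the solution of \eqref{e:SPDE}. Statement (2) is not displayed in this form in the references, so we indicate where it comes from. In \cite{MW3} the equation is rewritten as a fixed point problem that is polynomial in the unknown and in finitely many stationary stochastic terms. These terms converge as $\eps\to0$ \cite{MWX}. For data in $\Cc$, the problem is a contraction on a time interval that depends only on the norms of the data and of the stochastic terms. By the implicit function theorem, these norms also bound all derivatives with respect to the data. The a priori bound of \cite{MW3} depends only on the same stochastic norms, so the argument can be iterated up to time $T$.

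We mostly use \emph{mesoscopic} units, in which the Kac range is $1$, time is microscopic, and space is $\T_\eps=(\R/\eps^{-1}\Z)^3$. For $\phi(t,x)=\eta X(\eps^2t,\eps x)$, equation \eqref{e:reg} becomes
\begin{equation}\label{e:meso}
\partial_t\phi=D\Delta\phi+\eps(-g\phi^3+c_1\phi)+\eps^2c_2\phi+\fs\,\xi_1,
\qquad \eps^{-1}c_1+c_2=C_\eps+A .
\end{equation}
The value of $c_1$ is chosen in Section~\ref{s:renorm}.

\section{The linearised system}\label{s:linear}

\subsection{Polynomials}
Let $\mathcal B$ be the space of continuous functions of $\si$ for which all the norms
$\tn f_k=\|f\|_\infty+\sum_w(1+|w|)^k\osc_wf$ are finite. A \emph{test function} is a smooth map $u\colon\T_\eps\to\mathcal B$. A family of test functions is \emph{bounded at $x$} if, for all $k$ and $a$, the quantity $(1+|y-x|)^k\tn{\partial^au(y)}_k$ is bounded uniformly over $y$, $\ga$ and the family. We say \emph{bounded} when $x=0$, and write $u_x=u(\cdot-x)$. Set
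\[
Y(u)=\eta\sum_y\big[u(\ga y)(\tau_y\si)-\nu(u(\ga y))\big],\qquad \phi(x)=Y((K\mm)_x).
\]
Thus $h(z)=\beta\eta\,\phi(\ga z)$. For bounded $u$ we always have $|Y(u)|\le C\eta^{-1}$. Inside $Y$, elements of $\mathcal B$ are understood modulo constants.

A \emph{polynomial} is a finite sum of expressions $\int Y(u_1^i)\cdots Y(u_d^i)\,\alpha(di)$. It is bounded if the test functions and the total variation of $\alpha$ are. We may evaluate a polynomial at any linear functional $\ell$ in place of $Y$.

For bounded $f$, the expressions $\int\phi^a\nu(f)$ and $Y(\phi^af)$ are bounded polynomials. To see this, localise the variable $x$ by a continuous partition of unity, and expand the kernel $K(y-x)$ defining $\phi(x)$ in a Fourier series in $x$.

The move $(z,\iota)$ changes $Y(u)$ by $\eta\,(D_\iota u)(\ga z)(\tau_z\si)$, where
\[
(D_\iota u)(x)=\sum_w\nabla_\iota\big(u(x+\ga w)\circ\tau_w\big).
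\]
Here we have ignored a negligible error due to the periodic images of $z$. The operators $D_\iota$ and $B_a=\sum_\iota c_\iota^{(a)}D_\iota$ preserve bounded families. For constant $u$ they agree with those of Section~\ref{s:setting}.

We now expand the increment of a product $\prod Y(u_i)$, and expand the rates in $h$. This shows that $\LL$ acts on the product by choosing $k\ge1$ of its factors, say $u_1,\dots,u_k$, and replacing them with the sum over $a\ge0$ of
\begin{equation}\label{e:vertex}
\beta^a\eta^{a+k-2}\Big(\int\phi^a\,\nu(f)\,dx+\eta\,Y(\phi^af)\Big),\qquad
f=\sum_\iota c_\iota^{(a)}\prod_{i=1}^kD_\iota u_i .
\end{equation}
The replacement of a Riemann sum by an integral is negligible, by Poisson summation. If $|\phi|\le\eta^{-1/2}$, stopping the sum over $a$ at a high enough order leaves an error smaller than any prescribed power of $\eps$. If the $u_i$ are bounded at points $x_i$, then $f$ is bounded at $x_1$ and decays faster than any power of $\max_i|x_i-x_1|$.

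Write $\beta=1+\eps\mu_1+\eps^2\mu_2$, where $|\mu_1|,|\mu_2|\lesssim1$ are chosen later. Collecting the explicit powers of $\eps$ gives
\[
\LL\sim\sum_{n\in\{0,\frac12,1,\dots\}}\eps^n\VV_n .
\]
The operators $\VV_n$ still depend on $\ga$, with uniform bounds. For $a=0$ and $k=1$, the expression \eqref{e:vertex} equals $Y(Lu)$, because $\nu$ is stationary and translation invariant. Hence $\VV_0$ is an Ornstein--Uhlenbeck operator. It replaces one factor $Y(u)$ by $Y(\Lambda u)$, or two factors by $\Sigma(u,u')$, where
\[
\Lambda u=Lu+\big(K*\nu(B_1u)\big)\mm,\qquad
\Sigma(u,u')=\int\sum_\iota\nu\big(c_\iota^{(0)}D_\iota u\,D_\iota u'\big)\,dx .
\]
The next term is
\begin{equation}\label{e:Q}
\VV_{1/2}Y(u)=Q(u):=Y(\phi B_1u)+\int\phi^2\,\nu(B_2u).
\end{equation}
Call a quadratic polynomial \emph{mixed} if each of its products has one odd and one even factor. By (H2), $Q(u)$ is mixed when $u$ is odd.

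\subsection{Slow and fast modes}
Let $T_t=e^{t\Lambda}$.

\begin{lemma}\label{l:linear}
There are a smooth even cutoff $\chi_0$, equal to $1$ near $0$, and a smooth, even, real function $\la$ on a neighbourhood of its support, satisfying
\[
\la(q)=-D|q|^2+O(\ga^2|q|^2+|q|^4),\qquad\la(q)\le-D|q|^2/2,
\]
for which the following holds. Define $G_t$ by $\hat G_t=\chi_0e^{t\la}$. There is a bounded odd test function $\ee$ with $\Lambda\ee=\la(-i\nabla)\ee$ such that, for bounded $u$,
\begin{equation}\label{e:split}
T_tu=\rho_u*G_t*\ee+T_tu^\flat,\qquad u^\flat=u-\rho_u*G_0*\ee .
\end{equation}
Here $\rho_u$ is a bounded scalar test function, and the family $(e^{ct}T_tu^\flat)_{t\ge0}$ is bounded for some $c>0$. Moreover $\int\ee=e$ and $\int\rho_u=\int\pi_1(u)$. For even $u$ we have $\rho_u=0$ and $T_tu=P_tu$.
\end{lemma}

\begin{proof}
On the Fourier mode $q$, the operator $\Lambda$ is the rank one perturbation $f\mapsto Lf+b_q(f)\mm$, where
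\[
b_q(f)=\hat K(q)\sum_{w,\iota}e^{i\ga q\cdot w}\,\nu\big(c^{(1)}_\iota\nabla_\iota(f\circ\tau_w)\big).
\]
By Lemma~\ref{l:app}, the resolvent $R_\la=(\la-L)^{-1}$ is analytic on $\mathcal B$ modulo constants in a half-plane $\operatorname{Re}\la>-c$. With $\hat r_q(\la)=b_q(R_\la\mm)$, the resolvent of the perturbed operator is
\[
f\mapsto R_\la f+\frac{b_q(R_\la f)}{1-\hat r_q(\la)}\,R_\la\mm .
\]
Uniformly in $q$ we have $\hat r_q=\hat K(q)\hat r+O(\ga)$ and $\hat r_q(\la)=O(|\la|^{-1})$. By (H2), $\hat r_q$ is even in $q$ and real for real $\la$.

By (H3) and Rouch\'e's theorem, for small $q$ the denominator has exactly one zero $\la(q)$ in some half-plane $\operatorname{Re}\la>-c'$, and this zero is simple. Its expansion follows from $\hat K(q)=1-|q|^2+O(|q|^4)$ and $\hat r(\la)=1-\la/D+O(\la^2)$. For $q$ outside any given neighbourhood of $0$, there is no zero in some half-plane $\operatorname{Re}\la>-c''$.

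The second term of the resolvent is $O(|\la|^{-2})$, so we may move the contour of the inverse Laplace transform to the left. This leaves an exponentially small integral, with the same bound for all derivatives in $q$. For small $q$ it also leaves the residue $e^{t\la(q)}\varpi_q(f)e_q$, where
\[
\varpi_q=b_qR_{\la(q)},\qquad e_q=-R_{\la(q)}\mm\big/\hat r_q'(\la(q)).
\]
Note that $\varpi_0=\pi_1$ and $e_0=e$. Take a cutoff $\chi$ of small support that equals $1$ on the support of $\chi_0$. Put $\hat\ee=\chi e_q$ and $\hat\rho_u=\chi\varpi_q(\hat u)$. The part of the residue not included in $\rho_u*G_t*\ee$ lives away from $q=0$, so it decays exponentially. Finally, $b_q$ vanishes on even functions.
\end{proof}

The \emph{slow field} and its regularisations are
\[
X(x)=Y(\ee_x),\qquad X_r=G_r*X\quad(r\ge0).
\]
Thus $Y(u)=\int\rho_uX_0+Y(u^\flat)$. Let $\Pi_i$ be a smooth Fourier cutoff to frequencies of order at most $2^{-i}$, acting in the variable $x$.

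\begin{lemma}\label{l:fast}
Let $1\le N\le\eps^{-1/100}$. Let $\vartheta\le\eps^{-3}$ be a stopping time such that $|\phi|\le N$ on $[0,\vartheta)$. For bounded $u$ and bounded mixed $F$, the following bounds hold for the supremum over $0\le t\le\vartheta$ and $x$, and for $1\le2^i\le\eps^{-1}$.
\begin{enumerate}
\item $Y(u_x)\prec N$.
\item $\Pi_iF_x\prec N2^{-3i/2}+\eta N^3$.
\item $Y(u^\flat_x)\prec1$. If $u$ is odd, then $\Pi_iY(u^\flat_x)\prec2^{-3i/2}+\eps N^3$.
\item At time $0$, $Y(u_x)\prec1$ and $\Pi_i\big[Y(u_x)-\eta X^0(\eps x)\int\pi_1(u)\big]\prec2^{-3i/2}+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to treat a fixed point $(t,x)$, on the event $t\le\vartheta$. Indeed, spatial derivatives and the total jump rate are at most $\eps^{-C}$, and single jumps are smaller than the claimed bounds. A union bound over a grid of mesh $\eps^{C'}$ therefore costs only a factor $\eps^{-\kappa}$.

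We use the Burkholder--Davis--Gundy inequality in the form
\[
\|\sup|M|\|_p\le C\|\langle M\rangle^{1/2}\|_p+C\|\sup|\Delta M|\|_p .
\]
The martingale part of $Y(u_x)$ has a bracket that grows at rate $O(1)$, and jumps $O(\eta)$. After applying $\Pi_i$, both are multiplied by $2^{-3i}$.

(1) Apply Dynkin's formula to $t'\mapsto Y_{t'}(P_{t-t'}u_x)$ on $[-t_\ga,t]$. The initial term is negligible and the martingale is $\prec1$. The drift is at most $Ce^{-c(t-t')}\eta^{-1}\sup|h|\le Ce^{-c(t-t')}N$. At time $0$ the same argument applies with $N=1$.

(4) During $[-t_\ga,0]$, the drift in this formula equals
\[
\eta X^0(\eps x)\int\nu(B_1P_{-t'}u)+O_\prec(\eps e^{ct'}).
\]
Integrating in time gives (4).

(2) The form $\Sigma$ vanishes on pairs of opposite parity. So $e^{t\VV_0}F$ is obtained by applying $T_t$ to each factor. The even factor decays exponentially and the odd one grows at most polynomially. Hence $e^{t\VV_0}F$ is $e^{-ct}$ times a bounded mixed polynomial. Apply Dynkin's formula to $\Pi_ie^{(t-t')\VV_0}F_x$ on $[0,t]$. By (1), the martingale is $\prec N2^{-3i/2}$ and the drift contributes $O_\prec(\eta N^3)$. The term at time $0$ is bounded by the same argument on $[-t_\ga,0]$, with $P$ in place of $T$.

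(3) Apply Dynkin's formula to $Y_{t'}(T_{t-t'}u_x^\flat)$ on $[0,t]$. The initial term is controlled by (4), since $\int\pi_1(u^\flat)=0$. The drift is $\eta\,Q(T_{t-t'}u^\flat_x)+O_\prec(\eps N^3e^{-c(t-t')})$. This gives the first bound. For odd $u$ the polynomial $Q$ is mixed, and (2) gives the second.
\end{proof}

\section{The graph expansion}\label{s:graphs}

Fix a small $\delta>0$, to be chosen in Section~\ref{s:proof}, and set
\begin{equation}\label{e:par}
s=\eps^\delta,\qquad S=\eps^{-2}s,\qquad N=s^{-1/15},\qquad n_0=\lceil30/\delta\rceil .
\end{equation}
The intervals on which we expand have macroscopic length $s$ and mesoscopic length $S$. Each order of the expansion will gain a factor $\sqrt s\,N^2\le s^{1/3}$. Only finitely many orders are ever used.

We treat the particle system and equation \eqref{e:meso} in parallel, and mark objects belonging to \eqref{e:meso} with a bar when the distinction matters. For \eqref{e:meso}, the state is the function $X=\phi$, we have $T_t=G_t=e^{tD\Delta}$, and the generator is exactly $\VV_0+\eps\VV_1+\eps^2\VV_2$.

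Let $t,r\in[0,S]$ and $O=X_r(x_1)\cdots X_r(x_d)$. Define polynomials $U_n(t)O$ by
\begin{equation}\label{e:dyson}
\partial_tU_nO=\VV_0U_nO+\sum_{0<a\le n}\VV_aU_{n-a}O,\qquad U_n(0)O=\mathbf 1_{n=0}\,O .
\end{equation}
Duhamel's formula writes $U_n(t)O(\ell)$ as a finite sum of graphs, which we read backwards in time. Each test function is a \emph{line} and evolves by $T$. A \emph{bare vertex} is either $\Sigma$ or a term of some $\VV_a$ with $a>0$, and its time is integrated over $[0,t]$. It absorbs $k\ge1$ lines, which we call its \emph{outputs}. It emits the factors of the polynomial \eqref{e:vertex}, which we call its \emph{inputs}. Lines that reach time $0$ are evaluated by $\ell$. Since $T_{t'}(G_r*\ee)=G_{r+t'}*\ee$, we may regard $O$ as having $d$ inputs at the points $(t+r,x_a)$.

\subsection{Reduction to scalar graphs}
Choose $\zeta\in C_c^\infty((\frac14,4))$ with $\sum_{i\in\Z}\zeta(4^{-i}t)=1$ for $t>0$. For $i\ge1$ let $G^i(t,x)=\zeta(4^{-i}t)G_t(x)$, and let $G^>=\sum_{i\ge1}G^i$. We split every line into its \emph{long} part $\rho_u*G^>(t,\cdot)*\ee$ and its \emph{short} part, which is the rest. By Lemma~\ref{l:linear}, short lines decay exponentially in time.

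A \emph{cluster} is a set of bare vertices connected by short lines. Insert $\ee_y$ at each of its free outputs, and apply $u\mapsto\rho_u(y)$ at each of its free inputs. The cluster becomes a scalar measure in the space-time positions of these \emph{legs}. Let $V^1_{n,j,k}$ be the sum of the clusters of order $n$ with $j$ free inputs and $k$ free outputs. We account for long lines that reach time $0$ by including
\[
V^1_{0,0,1}=\delta_0(dt')\,\ell(\ee_y)\,dy .
\]
The part of a graph that is joined to $O$ by short lines defines $O^1_{n,j,k}$ in the same way.

Pair inputs with a formal field $\psi$ and outputs with a formal field $\tilde\psi$. Form the series $V^1=\sum\eps^nV^1_{n,j,k}$ and $O^1=\sum\eps^nO^1_{n,j,k}$, with the usual symmetry factors. With $\Delta_G=\iint G(z-z')\frac{\delta}{\delta\psi(z)}\frac{\delta}{\delta\tilde\psi(z')}$, the sum over long lines is
\begin{equation}\label{e:MSR}
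\sum_n\eps^nU_n(t)O=e^{\Delta_{G^>}}\big(O^1e^{V^1}\big)\big|_{\psi=\tilde\psi=0}.
\end{equation}
We record four properties of these vertices.

\smallskip\noindent\emph{(a) Counting.} If $b$ denotes the degree in $\ell$, then
\begin{equation}\label{e:count}
j+k+b\le2n+2\quad\text{for }V,\qquad j+k+b\le2n+d\quad\text{for }O .
\end{equation}
This holds for \eqref{e:vertex}, and it is preserved when vertices are joined. The only terms of $V$ of order $0$ have types $(0,0,1)$ and $(0,0,2)$, and they have no inputs.

\smallskip\noindent\emph{(b) Causality.} Every term of $V$ has an output, and none of its inputs is later than its latest output.

\smallskip\noindent\emph{(c) Decay.} A cluster is a composition of short lines and maps \eqref{e:vertex}. Its mass per unit volume therefore decays faster than any power of its diameter. The factors $\ell(u)$ in it involve translates of a bounded family of test functions, integrated against a finite measure. So there are a probability measure $\alpha$ on a bounded family and an exponent $p$, both independent of $t$, such that by H\"older's inequality each factor $\ell$ costs at most a constant times
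\[
\|\ell\|_*=\Big(\int\sup_x|\ell(u_x)|^p\,\alpha(du)\Big)^{1/p}.
\]
We give $\alpha$ atoms at $K\mm$ and at $\ee$, and multiply $\|\cdot\|_*$ by a constant so that it dominates $\|\phi\|_\infty$ and $\|X\|_\infty$. We also let $\alpha$ cover the clusters that have one additional bare vertex at time $0$, which occur in $\VV_aU_nO$.

For \eqref{e:meso}, a cluster is a forest of integrable kernels joined by smooth noise covariances. The same bounds hold, with $\|\ell\|_*=\|\phi\|_\infty$.

\smallskip\noindent\emph{(d) Bulk vertices.} Define $V^{1,\mathrm b}$ by letting the times range over $\R$ and discarding all terms that contain $\ell$. It is invariant under space-time translations and under $x\mapsto-x$. By (H2) it vanishes unless $j+k$ is even, which forces $n$ to be an integer. Let $\langle V\rangle$ be the \emph{mass} of a translation invariant vertex, that is, its integral over all legs but one.

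\begin{lemma}\label{l:mass}
The masses of $V^{1,\mathrm b}_{0,0,2}$ and of $V^{1,\mathrm b}_{1,3,1}$ are the same for the two models. For $n=1,2$, among the vertices of order $n$ with $j\ge1$, the parameter $\mu_n$ enters only $V^{1,\mathrm b}_{n,1,1}$, and it contributes $D\mu_n$ to its mass.
\end{lemma}

\begin{proof}
To compute a mass, we insert the constant test function $e$ at the outputs and apply $\int\pi_1$ at the inputs. In particular $\phi$ is replaced by $\pi_1(\mm)=1$. The vertex $\Sigma$ gives the variance $\fs^2$. The term $\mu_n\int\phi\,\nu(B_1u)$ gives $\mu_n\nu(B_1e)=D\mu_n$.

By \eqref{e:count}, clusters of type $(1,3,1)$ are trees. A single vertex gives $\nu(B_3e)+\pi_1(B_2e)$. Two vertices $Q$ joined by a line give zero if the line is odd, because $\pi_1$ vanishes on even functions. If the line is even, it is entirely short, and the two vertices give $(\pi_1B_1+\nu B_2)(-L)^{-1}B_1e=\pi_2(B_1e)$. The total is $D\pi_3(\mm)=-g$.
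\end{proof}

\subsection{Size of a state}
We measure states by
\begin{equation}\label{e:norm}
\|\ell\|=\|\ell\|_*+\sup_{0\le r\le S}(1+r)^{1/4}\|X_r\|_\infty .
\end{equation}
The bound $\|\ell\|\le N$ implies $\|\Pi_iX\|_\infty\le CN2^{-i/2}$ for $4^i\le CS$. Indeed, on frequencies $|q|\le C2^{-i}$ the multiplier $e^{4^i\la}$ has a uniformly smooth inverse at that scale.

We call a particle state \emph{balanced} if
\begin{equation}\label{e:bal}
\int_0^\infty\sup_x\big|\Pi_i\,e^{t'\VV_0}Q(\ee_x)(\ell)\big|\,dt'\le N^22^{-i/2}\qquad\text{for }1\le4^i\le100S .
\end{equation}
Without such a condition, the even observables could give the slow field a macroscopic kick in a microscopic time.

\section{Renormalisation}\label{s:renorm}

We sum over the lines $G^i$ in increasing order of $i$, by setting
\[
e^{V^{i+1}}=e^{\Delta_{G^i}}e^{V^i},\qquad O^{i+1}e^{V^{i+1}}=e^{\Delta_{G^i}}\big(O^ie^{V^i}\big).
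\]
The bulk vertices $V^{i,\mathrm b}$ are defined by the same recursion. Each step is a sum over connected graphs, and it preserves (a) and (b). In particular no term of $V$ without outputs arises, since the latest output of a graph cannot be joined to any of its inputs.

Let $\RR$ be the rescaling $(\RR V)(f)=2^{-5}V(f\circ\mathsf d)$, where $\mathsf d(t,x)=(t/4,x/2)$ acts on every leg. It preserves masses. Define
\[
\om=n+\tfrac12j+\tfrac52k-5,\qquad \sV^i_{n,j,k}=2^{-i\om}\RR^iV^i_{n,j,k},\qquad \sG^i(t,x)=2^{3i}G^i(4^it,2^ix),
\]
and define $\sO^i$ by the same formula as $\sV^i$. The recursion becomes
\begin{equation}\label{e:flow}
\sV^{i+1}_{n,j,k}=2^{-\om}\RR\big(\sV^i_{n,j,k}+\sS^i_{n,j,k}\big),
\end{equation}
where $\sS^i$ is the sum of the connected graphs with vertices $\sV^i$ and at least one line $\sG^i$.

This system is triangular. Apart from vertices of order $0$, the source $\sS^i_{n,j,k}$ involves only vertices of order less than $n$, or of order $n$ with more than $j$ inputs. All inductions below run over increasing $n$ and, for fixed $n$, over decreasing $j$.

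Let $I=\lfloor\log_2\eps^{-1}\rfloor$. For $i\le I$, the kernels $\sG^i$ are uniformly smooth and rapidly decaying. By Lemma~\ref{l:linear}, in each Schwartz norm,
\begin{equation}\label{e:G}
\sG^i-\bar\sG^i=O(4^{-i}+\ga^2)=O(2^{-2i/3}).
\end{equation}

\subsection{Norms}
Let $B$ be a tuple of unit space-time cubes, one for each leg. Let $|V|_B$ be the supremum of $|V(f)|$ over $f$ supported in the doubled cubes, with all derivatives of order at most two in each leg bounded by $1$. Set
\[
\|V\|=\max_a\sup_{B_a}\sum_{(B_{a'})_{a'\neq a}}(1+\operatorname{diam}B)^8\,|V|_B,\qquad \|V\|_1=\sum_B|V|_B .
\]
The \emph{boundary} at scale $i$ consists of the times $0$ and $4^{-i}t$. Define $\|V\|_\partial$ like $\|V\|$, but with the distance from $B$ to the boundary added to $\operatorname{diam}B$.

\begin{lemma}\label{l:norms}
\begin{enumerate}
\item The norm $\|\cdot\|$ of a connected graph is bounded by a constant times the product of the norms $\|\cdot\|$ of its vertices and of suitable Schwartz norms of its lines. The same holds if the graph and one of its vertices are measured in $\|\cdot\|_\partial$, or in $\|\cdot\|_1$.
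\item Uniformly in $m\ge0$,
\[
\|\RR^mV\|\le C\|V\|,\qquad\|\RR^mV\|_\partial\le C2^{-2m}\|V\|_\partial,\qquad\|\RR^mV\|_1\le C2^{-5m}\|V\|_1 .
\]
\item If $V$ is translation invariant and has mass zero, then $\|\RR^mV\|\le C2^{-m}\|V\|$. If it also has two legs and is invariant under $x\mapsto-x$, then $\|\RR^mV\|\le C2^{-2m}\|V\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Insert a partition of unity at each internal leg. On each tuple of cubes, the product of the lines is a test function that decays rapidly in their lengths. The weight of the graph is at most a constant times the product of the weights of its vertices and lines. Now sum over the cubes along a spanning tree, from the leaves to the root. The root is the vertex with the fixed leg, or the vertex measured in $\|\cdot\|_1$.

(2) The preimage of a unit cube consists of $O(2^{5m})$ unit cubes. This gives the first and third bounds. For the second, suppose first that the rescaled tuple has weight $O(1)$. The decay away from the boundary then replaces $2^{5m}$ by $2^{3m}$. For the other tuples, rescaling reduces the weight by a factor of order $2^{8m}$.

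(3) Again only rescaled tuples of diameter $O(1)$ matter. Since the mass is zero, we may subtract from $f\circ\mathsf d^m$ its value with all legs placed at the first one. On $B$, the difference and its derivatives are $O(2^{-m}(1+\operatorname{diam}B))$. In the symmetric case we may also subtract the term linear in $x_2-x_1$, which squares this factor.
\end{proof}

\subsection{Bulk vertices}
Let $v_i$ be the variance of the stationary field obtained by convolving $\fs\xi_1$ with $\bar G-\sum_{m\ge i}\bar G^m$. Then $|v_I-v_i|\le C2^{-i}$ for $i\le I$, and $v_I=\eps\mathfrak c_\eps+O(\eps)$. In \eqref{e:meso} we choose $c_1=3gv_I$, so that $c_2=O(\log\eps^{-1})$.

\begin{proposition}\label{p:bulk}
There are $\mu_1=O(1)$ and $|\mu_2|\lesssim1$, with $\mu_1$ and $\mu_2-A/D$ independent of $A$, such that for every type and all $i\le I$,
\[
\|\bar\sV^{i,\mathrm b}\|\lesssim1,\qquad\|\sV^{i,\mathrm b}-\bar\sV^{i,\mathrm b}\|\lesssim2^{-i/2}.
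\]
\end{proposition}

\begin{proof}
Fix a type and assume the claim for the earlier ones. Lemma~\ref{l:norms}(1) and \eqref{e:G} give $\|\bar\sS^i\|\lesssim1$ and $\|\sS^i-\bar\sS^i\|\lesssim2^{-i/2}$. By \eqref{e:flow},
\begin{equation}\label{e:duh}
\sV^i=(2^{-\om}\RR)^{i-1}\sV^1+\sum_{m<i}(2^{-\om}\RR)^{i-m}\sS^m .
\end{equation}
If $\om>0$, then $\om\ge1$, and the claim follows from Lemma~\ref{l:norms}(2). By (a), (b) and (d), exactly four types have $\om\le0$:
\[
(0,0,2),\quad(1,3,1),\quad(2,1,1)\quad\text{with }\om=0,\qquad\qquad(1,1,1)\quad\text{with }\om=-1 .
\]

The first two have no source, by \eqref{e:count}. Their masses agree by Lemma~\ref{l:mass}, so Lemma~\ref{l:norms}(3) applies to the difference.

For $(1,1,1)$, the vertex $\bar\sV^{i,\mathrm b}$ has both legs at the same point and has mass $2^i(c_1-3gv_i)=O(1)$. Let $d_i$ be the difference of the masses for the two models. Then $d_{i+1}=2(d_i+\langle\sS^i-\bar\sS^i\rangle)$. The sources do not depend on $\mu_1$, so by Lemma~\ref{l:mass} we can choose $\mu_1$ such that $d_I=0$. Solving backwards gives
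\[
|d_i|\lesssim\sum_{m\ge i}2^{i-m}2^{-m/2}\lesssim2^{-i/2}.
\]
No factor $\log\ga^{-1}$ has arisen up to this point, so the case $i=1$ gives $\mu_1=O(1)$. Now subtract from each term of \eqref{e:duh} the vertex of the same mass with coinciding legs, which is fixed by $\RR$. By Lemma~\ref{l:norms}(3), the remaining part of the difference is $\lesssim\sum_{m\le i}2^{i-m}2^{-2(i-m)}2^{-m/2}\lesssim2^{-i/2}$.

For $(2,1,1)$, formula \eqref{e:duh} gives $\|\bar\sV^{i,\mathrm b}\|\lesssim1$, because $i\le I\lesssim1$. We choose $\mu_2$ so that the masses agree at $i=I$, and argue as before. A change of $A$ changes $c_2$ by the same amount, and it changes none of the sources used so far. By Lemma~\ref{l:mass}, $\mu_2-A/D$ does not depend on $A$.
\end{proof}

This fixes $\beta_\ga=1+\eps\mu_1+\eps^2(\mu_2-A/D)$.

\subsection{Dependence on the initial state}
Let $\mathscr C_n(x,x')$ be the coefficient of $\eps^n$ in the formal covariance of $X_r(x)$ and $X_r(x')$ at time $t$, computed from the series $\sum\eps^nU_n(t)$.

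\begin{proposition}\label{p:series}
Let $t,r\le S$ and $\|\ell\|\le4N$. For both models and $0<a\le n$,
\begin{align}
\eps^n|U_nO|+\eps^n|\VV_aU_{n-a}O|&\lesssim(\sqrt sN^2)^nN^d(1+r)^{-d/4},\label{e:U}\\
\eps^n|\mathscr C_n(x,x')|&\lesssim(\sqrt sN^2)^n(1+r)^{-1/2}.\label{e:C}
\end{align}
For $r=S$, the bound \eqref{e:C} holds with the additional factor $(1+|x-x'|/\sqrt S)^{-8}$. If $\ell$ is a balanced particle state and $\bar\ell$ is the function $X_0$, then
\begin{equation}\label{e:comp}
\eps^n|U_nO(\ell)-\bar U_nO(\bar\ell)|\lesssim(\sqrt sN^2)^nN^d(1+r)^{-d/4-1/4}.
\end{equation}
\end{proposition}

\begin{proof}
Let $i_1$ be the least integer with $4^{i_1-1}\ge2S$. Lines $G^i$ with $i\ge i_1$ are longer than $t+r$ and do not contribute to \eqref{e:MSR}. Hence
\begin{equation}\label{e:top}
\eps^nU_nO=(\eps2^{i_1})^n\,\sO^{i_1}_{n,0,0},\qquad\eps2^{i_1}\le C\sqrt s .
\end{equation}
All bounds below are for $i\le i_1$. A term of degree $b$ in $\ell$ carries a factor $N^b$, which we leave out until the end.

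\emph{Boundary vertices.} Write $\sV^i=\theta^i\sV^{i,\mathrm b}+\sV^{i,\partial}$. Here $\theta^i$ is the product over the legs of a uniformly smooth function of time, which vanishes outside $[0,4^{-i}t]$ and equals $1$ at distance at least $1$ from the complement. We claim that
\begin{equation}\label{e:bdry}
\|\sV^{i,\partial}\|_\partial\lesssim1,\qquad\text{and}\qquad
\|\sV^{i,\partial}-\bar\sV^{i,\partial}\|_\partial\lesssim2^{-i/2}\quad\text{if $\ell$ is balanced}.
\end{equation}
For $i=1$ this follows from (c). The boundary parts satisfy \eqref{e:flow} with two kinds of sources. The first kind consists of graphs that contain a boundary vertex. The second kind consists of bulk graphs multiplied by a difference of cutoffs. This difference vanishes unless the graph comes within distance $O(1)$ of the boundary or straddles it. Both kinds are bounded in $\|\cdot\|_\partial$ by Lemma~\ref{l:norms}(1) and Proposition~\ref{p:bulk}. So are their differences between the two models, with the extra factor $2^{-i/2}$.

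By \eqref{e:duh} and Lemma~\ref{l:norms}(2), the induction goes through whenever
\[
\om+2=n+\tfrac12j+\tfrac52k-3\ge\tfrac12 .
\]
This leaves the types $(0,0,1)$ and $(\frac12,0,1)$, which we bound directly.

The vertex $\sV^i_{0,0,1}$ is $2^{i/2}$ times the average of $X$ against a $C^2$ function at scale $2^i$. By \eqref{e:norm} and a Littlewood--Paley decomposition, it is bounded by $C\sum_{m\le i}2^{(i-m)/2}4^{-(i-m)}\le C$. The function $X-X_0$ is bounded and has no low frequencies, so the difference between the two models is $O(2^{-3i/2})$.

The type $(\frac12,0,1)$ is absent for \eqref{e:meso}. For the particle system it consists of one vertex $Q(\ee_y)$ at a time $t'\le t$, with both inputs carried back to time $0$. Its density is $O(e^{-ct'})$, because one input is even. This gives the first bound in \eqref{e:bdry}. For $t'\le4^{i-1}$ the density equals $e^{t'\VV_0}Q(\ee_y)(\ell)$. Since $\om+2=0$, the rescaled vertex is the time integral of the average of this density at scale $2^i$. So \eqref{e:bal} gives the second bound.

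\emph{The observable.} The inputs of $O$ are at time $t+r$, and all outputs are at times at most $t$. So $O^i=O$ up to a scale $i_0$ with $2^{i_0}\asymp\sqrt{1+r}$, where we take $i_0=1$ for bounded $r$. At that scale, $\|\sO^{i_0}\|_1\lesssim(1+r)^{-d/4}$. From then on, $\sO^i$ satisfies a triangular recursion of the form \eqref{e:flow}. In the norm $\|\cdot\|_1$, its linear part has the exponent $\om+5\ge0$. Hence $\|\sO^i\|_1\lesssim(1+r)^{-d/4}$ for $i_0\le i\le i_1$.

Together with \eqref{e:top} and the bound $b\le2n+d$, this proves the estimate on $U_nO$ in \eqref{e:U}. For $i\ge i_0$, the lines and vertices of the two models differ by $\lesssim2^{-i_0/2}$. This proves \eqref{e:comp}.

The polynomial $\VV_aU_{n-a}O$ is given by the same graphs, with one marked bare vertex at time $0$. Clusters containing the mark are additional boundary vertices, or additional terms of $O^1$. They satisfy (a)--(c) and have order at least $\frac12$, so $\om+2\ge0$. This suffices for the first bound in \eqref{e:bdry}, and completes the proof of \eqref{e:U}.

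Finally, $\mathscr C_n$ is the sum of the graphs that connect the two inputs. It therefore has degree at most $2n$ in $\ell$, and \eqref{e:C} follows. If $r=S$, then $i_1-i_0=O(1)$. The graphs can then be estimated directly at scale $i_0$ in the weighted norm $\|\cdot\|$, which gives the spatial decay.
\end{proof}

\section{The non-linear system on a short interval}\label{s:window}

Fix $T>0$, and let $t_l=lS$ for $0\le l\le l_T=\lceil T/s\rceil$. Let $\vartheta$ be the first time $t\ge0$ at which $\|Y_t\|>N$, capped at $\eps^{-3}$. Lemma~\ref{l:fast} applies up to $\vartheta$. A move changes the state by $O(\eta)$ in the norm \eqref{e:norm}, so $\|Y_\vartheta\|\le2N$ if $\vartheta>0$. We write
\[
\mathsf x(t)=\eta^{-1}X_0(t,\cdot/\eps),\qquad \mathsf x_l=\mathsf x(t_l)
\]
for the slow field in macroscopic space units.

\begin{lemma}\label{l:window}
The following hold on the event $t_l<\vartheta$.
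\begin{enumerate}
\item For $r\le S$ and $O$ of degree $d\le50$,
\[
\Big|\E\big[O(Y_{t_{l+1}})\mathbf 1_{\vartheta>t_{l+1}}\,\big|\,\mathcal F_{t_l}\big]-\sum_{n\le n_0}\eps^nU_n(S)O(Y_{t_l})\Big|
\lesssim\eps^7+N^d\,\P(\vartheta\le t_{l+1}\,|\,\mathcal F_{t_l}).
\]
\item Uniformly in $t_l\le t\le t_{l+1}\wedge\vartheta$ and $r\le S$,
\[
(1+r)^{1/4}\|X_r(t)-X_{r+t-t_l}(t_l)\|_\infty\prec1 .
\]
\item If $Y_{t_l}$ is balanced and $\|\mathsf x_l\|_{\Cc}\le R$, then uniformly in the same $t$,
\[
\|\mathsf x(t)-e^{\eps^2(t-t_l)D\Delta}\mathsf x_l\|_{\Cc}\prec s^{1/20}.
\]
\end{enumerate}
The same statements hold for \eqref{e:meso}, with no balance condition.
\end{lemma}

\begin{proof}
Shift time so that $t_l=0$, fix $t\le S$, and put $F^O_{t'}=\sum_{n\le n_0}\eps^nU_n(t-t')O$. By \eqref{e:dyson}, all terms of order at most $n_0$ cancel in $(\partial_{t'}+\LL)F^O$. The coefficients of $F^O$ are at most a power of $\eps^{-1}$. We can therefore expand $\LL$ to a finite order at which the Taylor remainder contributes less than $\eps^{10}$. The finitely many terms that remain are bounded by \eqref{e:U}. Since $(\sqrt sN^2)^{n_0}\le\eps^{10}$, we obtain
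\begin{equation}\label{e:almost}
|(\partial_{t'}+\LL)F^O|\lesssim\eps^9\qquad\text{whenever }\|Y\|\le2N .
\end{equation}
Optional stopping at $t\wedge\vartheta$ gives (1).

Now take $O=X_r(x)$, and let $M$ be the martingale part of $F^O_{t'}(Y_{t'})$, stopped at $t\wedge\vartheta$. On $\{t\le\vartheta\}$,
\begin{equation}\label{e:dec}
X_r(t,x)=X_{r+t}(0,x)+\sum_{0<n\le n_0}\eps^nU_n(t)O(Y_0)+M_t+O(\eps^6).
\end{equation}
Put $W=F^{O^2}-(F^O)^2$. By \eqref{e:almost}, the process $W+\langle M\rangle$ is a martingale up to an error $O(\eps^6)$. By \eqref{e:C} and \eqref{e:U}, $|W|\lesssim v:=(1+r)^{-1/2}$ up to time $\vartheta$. So at every stopping time, the conditional expectation of the remaining increase of $\langle M\rangle$ is $\lesssim v$. The energy inequality for increasing processes \cite[VI.105]{DM} gives $\|\langle M\rangle\|_p\lesssim v$ for every $p$.

The polynomial $F^O$ is $\lesssim N\sqrt v$ on the ball of radius $4N$. Its Lipschitz constant on the ball of radius $2N$ is therefore $\lesssim\sqrt v$, and the jumps of $M$ are $\lesssim\eta\sqrt v$. Hence $M\prec\sqrt v$. By \eqref{e:U}, the sum in \eqref{e:dec} is $\lesssim s^{1/4}N^2\sqrt v\le\sqrt v$. Passing to suprema as in Lemma~\ref{l:fast} gives (2).

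For $S\le r\le\eps^{-2}$, the field $X_r$ is the convolution of $X_S$ with a kernel of bounded $L^1$ norm, and this kernel is $O(r^{-3/2})$ for $r\ge2S$. The spatial decay in Proposition~\ref{p:series} allows us to take $v=S^{-1/2}(S/r)^{3/2}$. The jumps of $M$ are $\lesssim\eta S^{-1/4}\le\sqrt v$. If the state is balanced, the term $n=\frac12$ in \eqref{e:dec} is bounded by \eqref{e:comp}, because $\bar U_{1/2}=0$. The terms with $n\ge1$ are bounded by \eqref{e:U}. We get
\[
\|X_r(t)-X_{r+t}(0)\|_\infty\prec S^{-1/4}\big((S/r)^{3/4}+\sqrt sN^3\big).
\]
The norm $\|\mathsf x\|_{\Cc}$ is comparable to $\sup_{r\le\eps^{-2}}(\eps^2(1+r))^{3/10}\eta^{-1}\|X_r\|_\infty$. Since $s^{1/4}N^3=s^{1/20}$, the last display and (2) give (3) with the multiplier $e^{t\la}$ in place of the heat semigroup. By Lemma~\ref{l:linear}, exchanging the two costs $O(N\eps^{1/10}+\ga^2R)$.

For \eqref{e:meso} the proof is the same, with It\^o's formula and without jumps. Parabolic regularity provides the polynomial H\"older bounds that are needed to pass to suprema.
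\end{proof}

Let $l_*$ be the first $l$ with $\|\mathsf x_l\|_{\Cc}>R$, or $l_T$ if there is none.

\begin{lemma}\label{l:good}
Outside an event of negligible probability, $\vartheta>t_{l_*}$, and for all $l\le l_*$ the state $Y_{t_l}$ is balanced and satisfies $\|Y_{t_l}\|\le s^{-1/18}$. Moreover $\mathsf x_0\to X^0$ in probability in $\Cc$.
\end{lemma}

\begin{proof}
The bounds of Lemma~\ref{l:fast} are uniform over bounded families, so they can be integrated against $\alpha$ and over $t'$. Outside a negligible event, these integrated bounds and those of Lemma~\ref{l:window}(2) hold with a loss of at most $s^{-1/1000}$. We work on the complement of that event.

Lemma~\ref{l:fast}(2) shows that all states up to time $\vartheta$ are balanced, since $\eta N2^{i/2}\le Cs^{1/4}N$ in the range of \eqref{e:bal}. Lemma~\ref{l:fast}(3) gives $\|Y\|_*\le C\|X_0\|_\infty+s^{-1/1000}$. Lemma~\ref{l:fast}(4) gives $\|Y_0\|\le s^{-1/18}$ and the convergence of $\mathsf x_0$.

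Suppose that $l<l_*$, $t_l<\vartheta$ and $\|Y_{t_l}\|\le s^{-1/18}$. By Lemma~\ref{l:window}(2), we have $\|Y_t\|\le Cs^{-1/18}<N$ up to time $t_{l+1}\wedge\vartheta$. Hence $\vartheta>t_{l+1}$. Since $\|\mathsf x_l\|_{\Cc}\le R$, we also have $\|X_{r+S}(t_l)\|_\infty\le CRs^{-1/20}S^{-1/4}$. Therefore $\|Y_{t_{l+1}}\|\le C(1+R)s^{-1/20}\le s^{-1/18}$, and the induction continues.
\end{proof}

The same argument applies to \eqref{e:meso} started from any of these $\mathsf x_l$: it leaves the ball of radius $N$ within time $S$ only with negligible probability.

\section{Proof of the main result}\label{s:proof}

Let the noise in \eqref{e:reg} be independent of the particle system, and write $\Phi_{l,l'}=\Phi^\eps_{ls,l's}$.

\begin{lemma}\label{l:step}
Let $\delta$ be smaller than an absolute constant. Let $\Psi\colon\Cc\to[-1,1]$ be an $\mathcal F_{t_l}$-measurable function whose $C^{50}$ norm on the ball of radius $R+1$ is $\lesssim1$. Then
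\[
\big|\E\big[\mathbf 1_{l<l_*}\big(\Psi(\mathsf x_{l+1})-\Psi(\Phi_{l,l+1}\mathsf x_l)\big)\big]\big|\lesssim s^2 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:good}, we may assume that $Y_{t_l}$ has the properties listed there, and we may discard the events on which either model exits during the interval. Let $y$ denote either $\mathsf x_{l+1}$ or $\Phi_{l,l+1}\mathsf x_l$. Let $y'$ be $y$ with a smooth Fourier cutoff at frequency $s^{-30}$. By \eqref{e:norm}, $\|y-y'\|_{\Cc}\le CNs^3$. By Lemma~\ref{l:window}(3),
\[
\|y'-e^{sD\Delta}\mathsf x_l\|_{\Cc}\prec s^{1/20}.
\]
So, up to an expected error $\lesssim s^2$, we may replace $\Psi(y)$ by the Taylor polynomial of $\Psi$ of degree $49$ at $e^{sD\Delta}\mathsf x_l$, evaluated at $y'$. This is one and the same polynomial for both models. It involves $O(s^{-90})$ Fourier coefficients of $y$, and its coefficients are $\lesssim1$.

Take $r=\eps^{-2}s^{60}$. Each of these Fourier coefficients is the corresponding coefficient of $\eta^{-1}X_r(\cdot/\eps)$ times a bounded multiplier. The multipliers of the two models differ by $O(\ga^2+\eps^2s^{-60})$. By Lemma~\ref{l:window}(1) and \eqref{e:comp}, the expectations of the Taylor polynomial in the two models therefore differ by $\lesssim\eps^{1/2}s^{-C_0}$. The exponent $C_0$ is an absolute constant. In particular it does not depend on $n_0$, because the factors $(\sqrt sN^2)^n$ are at most $1$. We choose $\delta$ so that $\eps^{1/2}s^{-C_0}\le s^2$.
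\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{Smooth cutoffs.} Give paths $(y_0,\dots,y_{l_T})$ the norm $\max_l\|y_l\|_{\Cc}$. Consider a family of at most $s^{-C}$ linear functionals $\mathsf L_i$ on paths, with norms bounded independently of $\ga$. Let $p$ be the least even integer above the logarithm of their number. Let $\theta\colon\R_+\to[0,1]$ be smooth, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Then $\Theta=\theta(\|(\mathsf L_i)\|_{\ell^p})$ satisfies
\[
\mathbf 1_{\max|\mathsf L_i|\le1}\le\Theta\le\mathbf 1_{\max|\mathsf L_i|\le4},
\]
and its $k$-th derivative is $O(p^k)\lesssim1$.

Let $\Delta_j$ be the Littlewood--Paley blocks. We always include in the family the functionals
\begin{equation}\label{e:fun}
(C/R)\,2^{-3j/5}\Delta_jy_l(x),\qquad 2^j\le s^{-2},\quad x\text{ in a grid of mesh }s^3 .
\end{equation}
On states of norm at most $N$, the blocks with $2^j>s^{-2}$ contribute $O(Ns^{1/5})=o(1)$ to the $\Cc$ norm. So for a suitable $C$, the function $\Theta$ vanishes on every path that contains such a state with $\|y_l\|_{\Cc}>R$.

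\emph{Replacement.} Let $F=f\Theta$, where $|f|\le1$ and $f$ is a smooth function, with bounded derivatives, of a fixed number of Fourier coefficients at a fixed number of times. Let $E_l$ be the event that all maps $\Phi_{l',l''}$ with $l\le l'\le l''\le l_T$ have $C^{50}$ norm at most $R'$ on the ball of radius $R+1$. These events increase with $l$, and $E_l$ depends only on the noise after time $ls$. Put
\[
H_l=\E\big[\mathbf 1_{E_l}\,F(\mathsf x_0,\dots,\mathsf x_l,\Phi_{l,l+1}\mathsf x_l,\dots,\Phi_{l,l_T}\mathsf x_l)\big].
\]
Condition on the noise after time $(l+1)s$, and let
\[
\Psi(y)=\mathbf 1_{E_{l+1}}F(\mathsf x_0,\dots,\mathsf x_l,y,\Phi_{l+1,l+2}\,y,\dots,\Phi_{l+1,l_T}\,y).
\]
On $\{l\ge l_*\}$ this function vanishes identically, outside the exceptional event of Lemma~\ref{l:good}. On $\{l<l_*\}$ we use Lemma~\ref{l:step}. This gives
\[
|H_{l+1}-H_l|\le\P(E_{l+1}\setminus E_l)+O(s^{3/2}).
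\]
Summing over the $O(1/s)$ intervals,
\[
\big|\E F\big((\mathsf x_l)_l\big)-\E F\big((\Phi_{0,l}\mathsf x_0)_l\big)\big|\le3\,\P(E_0^c)+O(s^{1/2}).
\]
Let $\ga\to0$ and then $R'\to\infty$. By Proposition~\ref{p:limit}(2), the left side tends to zero.

\emph{Convergence of the slow field.} Since $\mathsf x_0\to X^0$, Proposition~\ref{p:limit} shows that $\Phi^\eps_{0,\cdot}(\mathsf x_0)$ converges in $C([0,T],\Cc)$ to the solution of \eqref{e:SPDE}. Fix $a>0$. To \eqref{e:fun} we add, over the same range of $j$ and $x$, the functionals
\[
a^{-1}2^{-3j/5}\Delta_jy_l(x)\quad(j\ge j_0),\qquad a^{-1}2^{-3j/5}\Delta_j(y_l-y_{l'})(x)\quad(|l-l'|s\le\varrho).
\]
If $R$ and $j_0$ are large and $\varrho$ is small, then $\E\Theta$ is close to $1$ for the equation, and hence also for the particle system. So with high probability the path $(\mathsf x_l)$ stays in the ball of radius $R$, has uniformly small high frequencies, and has a small modulus of continuity. Its piecewise constant interpolation is therefore tight, with continuous limit points. Varying $f$ identifies the finite-dimensional distributions of any limit with those of the solution of \eqref{e:SPDE}. By Lemma~\ref{l:window}(3) and the smallness of the high frequencies, $\mathsf x(\cdot/\eps^2)$ has the same limit on $[0,T]$.

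\emph{The Kac field.} With $u=K\mm$ we have
\[
X_\ga(\eps^2t,\eps x)=\beta\eta^{-1}\Big(\int\rho_u(y-x)X_0(t,y)\,dy+Y_t(u^\flat_x)\Big),\qquad\int\rho_u=M_1=1 .
\]
The first term differs from $\mathsf x(t)$ by $o(1)$ in $\Cc$, since the high frequencies of $\mathsf x$ are uniformly small. By Lemma~\ref{l:fast}(3), the $\Cc$ norm of the second term is $\prec\eps^{1/10}+\eta N^3$ up to time $\vartheta$. As $T$ is arbitrary, the theorem follows.
\end{proof}

\appendix
\section{Quasi-local functions}\label{s:app}

The space $\mathcal B$ is an algebra. The oscillation of $\nabla_\iota(f\circ\tau_w)$ at a site $x$ outside the box of the moves is bounded both by a constant times $\osc_{x-w}f$ and by a constant times the oscillations of $f$ near $-w$. Taking the geometric mean of these bounds gives
\[
\tn{\nabla_\iota(f\circ\tau_w)}_k\le C(1+|w|)^{-k}\tn f_{k'}\qquad\text{for some }k'=k'(k).
\]
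So $D_\iota$ and $B_a$ are continuous on $\mathcal B$ and preserve bounded families of test functions.

\begin{lemma}\label{l:app}
Under \textup{(H1)}, for every $k$,
\[
\tn{P_tf-\nu(f)}_k\le C_ke^{-ct/2}\,\tn f_{2k+6}.
\]
\end{lemma}

\begin{proof}
By approximation, (H1) extends to $\mathcal B$. It gives $\osc_wP_tf\le Ce^{-ct}\tn f_0$ for every $w$.

Let $f'$ be obtained from $f$ by freezing the spins at distance more than $|w|/2$ from the origin. Then $\|f-f'\|_\infty\le C(1+|w|)^{-2k-6}\tn f_{2k+6}$. Finite speed of propagation \cite[Theorem I.3.9]{Lig} gives $\osc_wP_tf'\le e^{C_1t-|w|/2}\tn f_0$. Hence, for $|w|\ge4C_1t$,
\[
\osc_wP_tf\le C(1+|w|)^{-2k-6}\tn f_{2k+6}.
\]
Use the first bound for $|w|\le4C_1t+e^{ct/(2k+6)}$ and the second bound for all other $w$.
\end{proof}

\end{document}
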